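\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\DeclareMathOperator\cDes{cDes}
\newcommand\om{\omega}
\newcommand\blk[2]{\langle #1\rangle_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\title{Cyclic descents for convex and polar symmetric simple Venn diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rotationally symmetric Venn diagrams with $n$ curves exist exactly when $n$ is prime, by results of Henderson and of Griggs, Killian and Savage. The diagrams of the general construction have points lying on many curves. Simple symmetric diagrams have been found for $n\le 23$, those with $n\ge 11$ by computer, and convex ones only for $n\le13$.

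In this paper we construct, for every prime $n$, a simple symmetric Venn diagram made of $n$ congruent convex curves. The construction is explicit. It uses the cyclic descents of a binary word to choose a representative of each necklace, and lists the representatives by adjacent transpositions. We also construct such diagrams with polar symmetry for $n=11$ and $n=13$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $[n]=\{1,\dots,n\}$. An {\em $n$-Venn diagram} consists of $n$ simple closed curves in the plane, meeting in finitely many points, such that for every $S\subseteq[n]$ the points inside the curves indexed by $S$ and outside the others form a nonempty connected region. It is {\em simple} if no point lies on three curves and all intersections are crossings. It is {\em convex} if every curve is convex, and {\em symmetric} if a rotation by $2\pi/n$ permutes the curves cyclically. The familiar three circles have all three properties.

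Henderson~\cite{Henderson} observed that a symmetric diagram with $n\ge2$ curves requires $n$ to be prime; see also~\cite{WW}. The converse took forty years.

\begin{theorem}[\cite{GKS}]
For every prime $n$ there is a symmetric $n$-Venn diagram.
\end{theorem}

These diagrams have $\binom{n}{\lfloor n/2\rfloor}$ intersection points, whereas a simple diagram has $2^n-2$. Killian, Ruskey, Savage and Weston~\cite{KRSW} raised the number to asymptotically at least $2^{n-1}$. A general construction of simple symmetric diagrams is listed as an open problem in~\cite{RW}, \cite[Question 2.1]{Kahle} and~\cite{BGMV}.

Progress has come one prime at a time. Gr\"unbaum~\cite{Gr75} gave a simple symmetric diagram for $n=5$, and he and Edwards~\cite{Gr92,Edwards} gave diagrams for $n=7$. Mamakani and Ruskey~\cite{MR12,MR14} found convex examples for $n=11,13$ by computer. Recently Dzoba~\cite{Dzoba} found examples for $n=17,19,23$. His diagrams are not monotone, and so cannot be drawn with convex curves~\cite{BGR}. Our main result covers all primes, in the convex form.

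\begin{theorem}\label{thm:main}
For every prime $n$ there is a simple symmetric $n$-Venn diagram whose curves are smooth and strictly convex.
\end{theorem}

A symmetric diagram is {\em polar symmetric} if it can be drawn on the sphere so that, besides the rotation, it is preserved by a half-turn exchanging the two poles. Simple examples with seven curves are known~\cite{Edwards}, and the survey~\cite{RW} asks for an example with eleven. Mamakani and Ruskey~\cite{MR12} proved that their crosscut symmetric diagrams are never polar symmetric for $n>7$. We know of no earlier simple example with more than seven curves.

\begin{theorem}\label{thm:polar}
For $n=11$ and $n=13$ there is a simple, convex, symmetric $n$-Venn diagram which is polar symmetric.
\end{theorem}

\medskip

Our starting point is the study of cyclic descents of two-row shapes by Adin, Elizalde and Roichman~\cite{AER}. The {\em cyclic descent set} of a word $x\in\{0,1\}^n$ is
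\[
\cDes(x):=\{i\in[n] \,:\, x_i=1,\ x_{i+1}=0\},
\]
with indices modulo $n$. Two of their observations~\cite[Section 4.2]{AER} are used here. Rotating a word rotates its cyclic descent set. Moreover, the words with a given cyclic descent set form a product of chains, whose lengths are determined by the cyclic differences of the set. Thus a rule that chooses a rotation from the cyclic descents alone selects whole products of chains, and such products are easy to draw.

The same cyclic differences are the block codes of~\cite{GKS}. The new point is to retain only the cyclic descents with an odd difference. (Odd gaps also govern Eastman's choice of rotations for comma-free codes~\cite{Eastman}.) This merges the products into larger ones, in which each retained descent is followed by a free letter. The free letter lets us traverse a part of the diagram, retrace it, and then move the descent two places.

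\medskip

The paper is organized as follows. Section~\ref{sec:prel} translates the problem into one about adjacent transpositions. Section~\ref{sec:reps} chooses the necklace representatives, and Section~\ref{sec:sweep} lists them, proving Theorem~\ref{thm:main}. Section~\ref{sec:polar} proves Theorem~\ref{thm:polar}, and Section~\ref{sec:final} contains a summary and open problems. Two circles settle $n=2$, so from now on $n$ is an odd prime.

\section{Preliminaries}\label{sec:prel}

We identify subsets of a finite set $E$ with binary words indexed by $E$. For families $X,Y$ on disjoint ground sets, let $X\times Y:=\{S\cup T: S\in X,\ T\in Y\}$. The interval $[a,b]$ is empty if $b<a$.

\subsection{Sweeps and Venn diagrams}

A {\em flag} on $E$ is a list $\gamma$ of the elements of $E$ in some order. Its initial segments, from $\varnothing$ to $E$, form a chain $C(\gamma)$. The sets of $C(\gamma)$ other than $\varnothing$ and $E$ are its {\em inner sets}. A {\em flip at position $k$} exchanges the $k$th and $(k+1)$st entries. It replaces the $k$-element set of the chain by another one, which it is said to {\em create}. Flags on disjoint sets are concatenated by juxtaposition.

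\begin{definition}
A {\em sweep} of $X\subseteq 2^E$ from $\gamma$ to $\gamma'$ is a sequence of flips carrying $\gamma$ to $\gamma'$, such that the sets of $C(\gamma)$ and the created sets together list each member of $X$ exactly once. We then call $X$ {\em sweepable from $\gamma$}.
\end{definition}

A sweep read backwards is a sweep of the same family. Sweeps are essentially the crossing sequences of~\cite{MR12}, and the following translation is standard; compare~\cite{BGR}. For a flag $\gamma$ on $[n]$, let $c+\gamma$ be obtained by adding $c$ modulo $n$ to each entry. A {\em necklace} is a rotation class of nonconstant words of length $n$. Since $n$ is prime, each necklace has $n$ members.

\begin{lemma}\label{lem:venn}
Let $c\not\equiv0\pmod n$. Suppose that a sequence of flips carries a flag $\gamma$ on $[n]$ to $c+\gamma$, and creates exactly one member of each necklace. Then there is a simple symmetric $n$-Venn diagram with smooth, strictly convex curves.
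\end{lemma}

\begin{proof}
Let $L$ be the number of flips. Repeating the sequence of positions $n$ times gives flags $\gamma^0,\dots,\gamma^{nL}=\gamma^0$ with $\gamma^{t+L}=c+\gamma^t$. Every proper nonempty subset of $[n]$ is created exactly once.

Let $h_i(2\pi t/(nL))$ be the position of $i$ in $\gamma^t$. Interpolate between consecutive values using one fixed smooth increasing bijection $\phi$ of $[0,1]$, flat at both ends, with $\phi(1-z)=1-\phi(z)$ and $\phi'(1/2)>0$. Let the $i$th curve be $r=R-h_i(\theta)$ in polar coordinates. Each flip gives one transversal crossing of two curves, and there are no other intersections. Rotation by $2\pi/n$ takes curve $i$ to curve $i+c$. For large $R$ we have $r>0$ and $r^2+2r'^2-rr''>0$, so the curves are strictly convex.

For $0<k<n$, the space between the $k$th and $(k+1)$st outermost curves is cut into connected regions by the flips at position $k$. Each region lies inside exactly the curves of the set created by the flip that opens it. So each proper nonempty subset has exactly one region. The outer and the central regions correspond to $\varnothing$ and $[n]$.
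\end{proof}

\subsection{Products and jumps}

The next lemma is the reflection principle behind the reflected Gray code. With one added letter, it produces the crosscuts of~\cite{MR12}.

\begin{lemma}\label{lem:prod}
Let $X_0,\dots,X_\ell\subseteq2^E$ each have a sweep from $\gamma$ to $\gamma'$. Let $\pi$ be a flag of length $\ell$ on a set disjoint from $E$, with initial segments $\Pi_0,\dots,\Pi_\ell$. Put $\gamma^*=\gamma$ if $\ell$ is odd, and $\gamma^*=\gamma'$ if $\ell$ is even. Then $\bigcup_i X_i\times\{\Pi_i\}$ has a sweep from $\gamma\pi$ to $\pi\gamma^*$, and a sweep from $\pi\gamma$ to $\gamma^*\pi$.
\end{lemma}

\begin{proof}
In stage $i=0,\dots,\ell$ the flag is $\pi_1\cdots\pi_i\,\delta\,\pi_{i+1}\cdots\pi_\ell$, and $\delta$ runs through the sweep of $X_i$, forwards for even $i$ and backwards for odd $i$. Between stages $i-1$ and $i$, move $\pi_i$ to the left across $\delta$. This move creates $S\cup\Pi_i$ for all $S\in C(\delta)\setminus\{E\}$. The set $E\cup\Pi_i$ belongs to the initial chain, and stage $i$ creates the rest of $X_i\times\{\Pi_i\}$. This is the first sweep. For the second, read the first backwards, after exchanging $\gamma$ and $\gamma'$ if $\ell$ is even.
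\end{proof}

Usually all the $X_i$ are equal to one family $X$, and the union is $X\times C(\pi)$. We then speak of {\em attaching} $\pi$ on the right or on the left.

A {\em descent} of a word on $[a,b]$ is an index $i\in[a,b-1]$ with $x_i=1$ and $x_{i+1}=0$. Let $\om[a,b]$ be the flag $(b,b-1,\dots,a)$, and define
\begin{align*}
N[a,b]&:=\{\text{words on $[a,b]$ without descents}\}=C(\om[a,b]),\\
Z[a,b]&:=\{\text{words on $[a,b]$ without descents at } a,a+2,a+4,\dots\}.
\end{align*}
The family $Z[a,b]$ is the product of the chains $C(a+1,a)$, $C(a+3,a+2),\dots$, with a last factor $2^{\{b\}}$ if the interval has odd length. Attaching these factors one at a time gives the following.

\begin{corollary}\label{cor:attach}
If $X$ is sweepable from $\gamma$, and its ground set is disjoint from $[a,b]$, then $X\times N[a,b]$ and $X\times Z[a,b]$ are sweepable from $\gamma\,\om[a,b]$ and from $\om[a,b]\,\gamma$.
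\end{corollary}

Two flags on $E$ differ by a {\em jump} if one is carried to the other by $|E|-1$ flips, one at each position. In either direction, these flips create exactly the inner sets of the flag that they reach. This implies the next lemma.

\begin{lemma}\label{lem:glue}
Let $X_1,\dots,X_q\subseteq 2^E$ be pairwise disjoint except for $\varnothing$ and $E$. Suppose that $X_i$ has a sweep from $\gamma_i$ to $\gamma_i'$, and that $\gamma_i'$ and $\gamma_{i+1}$ differ by a jump for $i<q$. Then $\bigcup_i X_i$ has a sweep from $\gamma_1$ to $\gamma_q'$.
\end{lemma}

Our main example of a jump is {\em pulling} two adjacent entries $(a,b)$:
\[
\alpha\,a\,b\,\beta\ \longmapsto\ b\,\alpha\,\beta\,a .
\]
Here one exchanges $a$ and $b$, moves $b$ to the front, and moves $a$ to the end.

\section{Cyclic descents and necklace representatives}\label{sec:reps}

\subsection{Marked descents}

The cyclic descents of a nonconstant word $x$ cut it into {\em blocks} $0^i1^j$ with $i,j\ge1$. Call a cyclic descent {\em marked} if the block ending there has odd length. The number of marked descents is odd, since $n$ is odd. The cyclic distance from one marked descent to the next is odd and at least $3$; we call it a {\em gap}.

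Suppose that $n\in\cDes(x)$, so that $x_1=0$ and $x_n=1$. Let $m(x)=(m_1,\dots,m_r)$ list the marked descents in $[n-1]$ in increasing order. This list can be read from left to right: $m_1$ is the first descent at an odd position, and $m_{i+1}$ is the first descent after $m_i$ whose parity differs from that of $m_i$. In particular,
\begin{equation}\label{eq:list}
m_i\equiv i \pmod 2,\qquad m_{i+1}\ge m_i+3,\qquad 3\le m_1,\qquad m_r\le n-2.
\end{equation}
The descent $n$ is marked if and only if $r$ is even. Put $g_i=m_{i+1}-m_i$. For $r\ge2$, the sequence of gaps starting at $m_1$ is therefore
\[
G(m):=\begin{cases}
(g_1,\dots,g_{r-1},\ n-m_r,\ m_1) & \text{if $r$ is even},\\
(g_1,\dots,g_{r-1},\ n-m_r+m_1) & \text{if $r$ is odd}.
\end{cases}
\]

\subsection{Admissible lists}

A sequence of integers is a {\em Lyndon word} if it is lexicographically smaller than all its nontrivial rotations. Equivalently, each proper nonempty suffix is greater than the prefix of the same length. So the first letter is a smallest letter, and it is smaller than the last one if the length exceeds $1$. We need two standard facts; see~\cite{Duval}.
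\begin{enumerate}[(L1)]
\item If $uav$ is a Lyndon word and $b>a$ are letters, then $ub$ is a Lyndon word.
\item If $w$ is a Lyndon word and $c>w_1$ is a letter, then $wc$ is a Lyndon word.
\end{enumerate}
Both follow at once from the description by suffixes.

\begin{definition}
A list $m=(m_1,\dots,m_r)$ satisfying~\eqref{eq:list} is {\em admissible} if $r\ge2$, $m_1>g_1$, and $G(m)$ is a Lyndon word.
\end{definition}

\begin{lemma}\label{lem:tree}
\begin{enumerate}[(i)]
\item A list $(s,y)$, with $s$ odd and $y\le n-3$ even, is admissible if and only if $g=y-s$ satisfies $3\le g\le n-y$ and $2g<y$.
\item Deleting the last entry of an admissible list of length $r\ge3$ leaves an admissible list.
\item If $m$ is admissible, then the values $j$ for which $(m,j)$ is admissible, if there are any, form a progression $j_0,j_0+2,\dots,j_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The condition $s>g$ is the same as $2g<y$. Under this condition, $(g,n-y,s)$ is a Lyndon word exactly when $g\le n-y$.

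(ii) The Lyndon word $G(m)$ begins with $g_1,\dots,g_{r-1}$. By (L1), the word $(g_1,\dots,g_{r-2},b)$ is Lyndon for every $b>g_{r-1}$. If $r$ is even, take $b=n-m_{r-1}+m_1$. If $r$ is odd, take $b=n-m_{r-1}$, and append $m_1>g_1$ using (L2).

(iii) Let $j<j'<j''$ have the same parity, with $(m,j)$ and $(m,j'')$ admissible. By (L1) applied to $G(m,j)$, the word $(g_1,\dots,g_{r-1},j'-m_r)$ is Lyndon. By (L2), it suffices to show that the remaining letters of $G(m,j')$ exceed $g_1$. This is clear for $m_1$ and for $n-j'+m_1$. If $r+1$ is even, we also need $n-j'>g_1$. In this case $n-j''$ is a letter of $G(m,j'')$, so $n-j'>n-j''\ge g_1$.
\end{proof}

\subsection{The representatives}

\begin{definition}\label{def:F}
Let $F$ be the set of words $x$ with $n\in\cDes(x)$ that satisfy one of the following conditions:
\begin{enumerate}[(1)]
\item $m(x)$ is empty;
\item $m(x)$ is admissible, and $x$ has no descent at a position smaller than $m_1-g_1$.
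\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:F}
The set $F$ contains exactly one member of each necklace.
\end{proposition}

\begin{proof}
We assign to each nonconstant word a cyclic descent, its {\em anchor}, in a way that commutes with rotation. It then suffices to show that $F$ consists of the words with anchor $n$.

If there is only one marked descent, it is the anchor. The words of this kind with anchor $n$ are those in (1).

Suppose that there are at least three marked descents. The cyclic sequence of gaps has prime sum, and its terms exceed $1$, so it is not a proper power. Hence there is a unique marked descent $\mu$ at which the sequence of gaps is a Lyndon word. Let $g$ be its first letter. The anchor is the nearest cyclic descent that precedes $\mu$ at a distance greater than $g$. The last gap exceeds $g$, so the anchor is either the marked descent preceding $\mu$ or lies between that descent and $\mu$.

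If the anchor is $n$, it follows that $r\ge2$, $m_1=\mu$ and $m_1>g=g_1$, and that there is no descent in $[1,m_1-g_1-1]$. This is (2). Conversely, (2) implies that $\mu=m_1$ and that the anchor is $n$.
\end{proof}

\begin{example}
For $n=11$ there are $2\cdot3^4=162$ words of type (1). The only admissible list is $(5,8)$. It contributes the $24$ words $0*p\,10*10*1$, where each $*$ is arbitrary and $p\in\{00,01,11\}$. Indeed, $162+24=(2^{11}-2)/11$.
\end{example}

\section{Sweeping the representatives}\label{sec:sweep}

\subsection{Sliding a descent}

Let $j,j+1\in E$. For a family $Y$ on $E\setminus\{j,j+1\}$, put
\[
\blk{Y}{j}:=\{S\cup\{j\}:S\in Y\}\cup\{\varnothing,E\}.
\]
Thus we insert a descent at $j$ and add the two constant words. A sweep of $Y$ from $\delta$ to $\delta'$ gives a sweep of $\blk Yj$ from $j\,\delta\,(j+1)$ to $j\,\delta'\,(j+1)$. If $j+2\in E$ and $Y$ is a family on $E\setminus\{j,j+1,j+2\}$, put
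\[
B_j(Y):=\blk{Y\times2^{\{j+2\}}}{j}.
\]
Here the letter at $j+2$ is free.

Now let $E=[a,b]\sqcup E'$, and fix a flag $\zeta$ on $E'$. Unless stated otherwise, $E'$ is empty. Define
\[
u_j:=\om[a,j]\;\zeta\;\om[j+1,b],\qquad
w_j:=\om[a,j-1]\;\zeta\;\om[j+3,b],\qquad
v_j:=j\,(j+2)\,w_j\,(j+1),
\]
where $a\le j\le b$ for $u_j$, and $a\le j\le b-2$ for $w_j$ and $v_j$.

\begin{lemma}\label{lem:slide}
Let $a\le j\le b-2$. The flags $u_{j+2}$ and $v_j$ differ by a jump. If $Y$ is sweepable from $w_j$, then $B_j(Y)$ has a sweep from $v_j$ to $u_j$.
\end{lemma}

\begin{proof}
Pulling $(j+1,j)$ in $u_{j+2}=(j+2)(j+1)\,j\,w_j$ gives $v_j$. By Lemma~\ref{lem:prod} with $\ell=1$, the family $Y\times2^{\{j+2\}}$ has a sweep from $(j+2)\,w_j$ to $w_j\,(j+2)$. Finally, $u_j=j\,w_j\,(j+2)(j+1)$.
\end{proof}

The final flag of the sweep of $Y$ plays no role in this lemma. By Lemma~\ref{lem:glue}, disjoint families $B_j,B_{j-2},B_{j-4},\dots$ can therefore be traversed one after another, in decreasing or in increasing order of the index.

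\subsection{The part after a marked descent}

Let $\om'[a,b]:=(a+1,a)\,\om[a+2,b]$ if $b>a$, and let $\om'[a,b]:=\om[a,b]$ otherwise.

\begin{lemma}\label{lem:Z}
The family $Z[a,b]$ has a sweep from $\om[a,b]$ to $\om'[a,b]$.
\end{lemma}

\begin{proof}
We may assume that $b>a+1$, since otherwise $Z[a,b]=N[a,b]$ and $\om'=\om$. Classify the words by their first descent $j$, which satisfies $j\equiv a+1\pmod2$. The words without descents form $C(u_b)$. If $j=b-1$ has the required parity, it gives $C(u_{b-1})$. Each $j\le b-2$ gives
\[
B_j\bigl(N[a,j-1]\times Z[j+3,b]\bigr),
\]
and the family in parentheses is sweepable from $w_j$ by Corollary~\ref{cor:attach}.

Start at $u_b=\om[a,b]$. If $j=b-1$ occurs, pull $(b,b-1)$ to reach $u_{b-1}$. Then traverse the families $B_j$ in decreasing order, using Lemma~\ref{lem:slide}. The last flag is $u_{a+1}=\om'[a,b]$.
\end{proof}

Let $m$ be admissible with $m_r\le n-3$, and put $a=m_r+3$. A word on $[a,n-1]$ continues the list $m$ by the rule preceding~\eqref{eq:list}: append its first descent of the parity of $a$, then the first later descent of the other parity, and so on. Let $T(m)$ be the family of words on $[a,n-1]$ for which the resulting list is admissible. The letter at $m_r+2$ does not affect this list, since a descent there has the parity of $m_r$.

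\begin{proposition}\label{prop:tail}
The family $T(m)$ is sweepable from $\om[a,n-1]$ and from $\om'[a,n-1]$.
\end{proposition}

\begin{proof}
We use downward induction on $m_r$. If no list $(m,j)$ is admissible, then $T(m)=Z[a,n-1]$ by Lemma~\ref{lem:tree}(ii), and Lemma~\ref{lem:Z} applies.

Otherwise let $j_0,j_0+2,\dots,j_1$ be as in Lemma~\ref{lem:tree}(iii). Classifying the words by their first descent of the parity of $a$ gives $T(m)=Z[a,j_0-1]\times T_0$, where $T_0$ is the family on $[j_0,n-1]$ given by
\[
T_0=Z[j_0,n-1]\cup D_{j_0}\cup D_{j_0+2}\cup\dots\cup D_{j_1},\qquad
D_j=\begin{cases}
B_j\bigl(Z[j_0,j-1]\times T(m,j)\bigr) & \text{if } j\le n-3,\\
\blk{Z[j_0,n-3]}{n-2} & \text{if } j=n-2.
\end{cases}
\]
These parts are disjoint except for the constant words. Use the flags $u_j,v_j,w_j$ of the interval $[j_0,n-1]$. For $j\le n-3$, the family $Z[j_0,j-1]\times T(m,j)$ is sweepable from $w_j$ by induction and Corollary~\ref{cor:attach}. So $D_j$ has a sweep from $u_j$ to $v_j$. If $D_{n-2}$ occurs, it is the last part, and it is sweepable from $u_{n-2}$.

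Start at either of the flags $\om[j_0,n-1]$ and $\om'[j_0,n-1]$, and sweep $Z[j_0,n-1]$ to the other one by Lemma~\ref{lem:Z}. In both flags, pulling $(j_0+1,j_0)$ gives $u_{j_0}$. Now traverse the families $D_j$ in increasing order. Hence $T_0$ is sweepable from both flags.

This completes the proof if $j_0=a$. If $j_0>a$, start with the sweep of $T_0$ from $\om[j_0,n-1]$, and attach $(j_0-1,j_0-2),\dots,(a+3,a+2)$ on the right. Then attach $(a+1,a)$, on the right to obtain $\om[a,n-1]$, or on the left to obtain $\om'[a,n-1]$.
\end{proof}

\subsection{The first two marked descents}

Let $F'$ be the restriction of $F$ to $[2,n-1]$, so that $F=\{S\cup\{n\}:S\in F'\}$. To a word $x\in F$ we assign an even number $y\le n-3$ as follows. In case (1) of Definition~\ref{def:F}, let $y$ be the first descent of $x$ in $[n-1]$, if there is one. In case (2), let $y=m_2$. This gives a decomposition
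\begin{equation}\label{eq:F}
F'=N[2,n-1]\cup B_2(H_2)\cup B_4(H_4)\cup\dots\cup B_{n-3}(H_{n-3}),
\end{equation}
whose parts are disjoint except for the constant words. The family $H_y$ has ground set $[2,y-1]\sqcup[y+3,n-1]$, and classifying its words by $s=m_1$ gives
\begin{equation}\label{eq:H}
H_y=\bigl(N[2,y-1]\times Z[y+3,n-1]\bigr)\ \cup\bigcup_{(s,y)\text{ admissible}}B_s(Y_s).
\end{equation}
Here, with $g=y-s$,
\[
Y_s=N[2,s-g]\times Z[s-g+1,s-1]\times Z[s+3,y-1]\times T(s,y).
\]
The first two factors of $Y_s$ say that there is no descent before $s-g$ and no descent at an odd position before $s$. The third says that there is no descent at an even position between $s$ and $y$. The parts of~\eqref{eq:H} are again disjoint except for the constant words.

\begin{proposition}\label{prop:H}
The family $H_y$ is sweepable from $\om[2,y-1]\,\om[y+3,n-1]$.
\end{proposition}

\begin{proof}
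Put $\zeta=\om'[y+3,n-1]$, and use the flags $u_j,v_j,w_j$ for the interval $[2,y-1]$ and this $\zeta$. By Proposition~\ref{prop:tail}, each $T(s,y)$ is sweepable from $\zeta$. Hence $Y_s$ is sweepable from $w_s$ by Corollary~\ref{cor:attach}.

The flag $\om[2,y-1]$ has even length. By Lemmas~\ref{lem:Z} and~\ref{lem:prod}, the first part of~\eqref{eq:H} has a sweep from $\om[2,y-1]\,\om[y+3,n-1]$ to $\zeta\,\om[2,y-1]$. If there are no other parts, we are done. Otherwise, by Lemma~\ref{lem:tree}(i), the values of $s$ form a progression $y-3,y-5,\dots$, and $y-3\ge5$.

The first value $s=y-3$ needs separate treatment. Put $\pi=\om[2,s-3]$, a flag of odd length $s-4$. Pulling $(s+1,s)$ in $\zeta\,\om[2,y-1]$ gives
\[
s\;\delta\,\pi\;(s+1),\qquad\text{where }\ \delta=\zeta\,(s+2)(s-1)(s-2).
\]
We have $Y_s\times2^{\{s+2\}}=X\times C(\pi)$, where
\[
X=T(s,y)\times2^{\{s+2\}}\times C(s-1,s-2)
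\]
is sweepable from $\delta$. Since $\pi$ has odd length, Lemma~\ref{lem:prod} gives a sweep of $B_s(Y_s)$ from $s\,\delta\,\pi\,(s+1)$ to $s\,\pi\,\delta\,(s+1)$.

If there are further values of $s$, pull $(s-1,s-2)$ in the last flag. The result is
\[
(s-2)\,s\;\pi\,\zeta\,(s+2)(s+1)\;(s-1)=v_{s-2}.
\]
The remaining parts of~\eqref{eq:H} can now be traversed in decreasing order by Lemma~\ref{lem:slide}.
\end{proof}

\subsection{Closing up}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the flags $u_j,v_j,w_j$ of the interval $[2,n-1]$. Proposition~\ref{prop:H} says that $H_y$ is sweepable from $w_y$. Start at $u_{n-1}$, whose chain is $N[2,n-1]$, and traverse the other parts of~\eqref{eq:F} in decreasing order. This is a sweep of $F'$ from $\om[2,n-1]$ to $u_2=2\,\om[3,n-1]$.

Put $n$ at the front and $1$ at the end of every flag. We obtain a sequence of flips from $\beta=(n,n-1,\dots,1)$ to
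\[
\beta'=(n,2,n-1,n-2,\dots,3,1),
\]
which creates each member of $F$ once, except for the inner sets of $\beta$. The flag $\beta'$ is obtained from $2+\beta=(2,1,n,n-1,\dots,3)$ by pulling $(1,n)$. Append the jump from $\beta'$ to $2+\beta$. It creates the inner sets of $2+\beta$, which are rotations of the inner sets of $\beta$. By Proposition~\ref{prop:F}, the whole sequence creates exactly one member of each necklace. Lemma~\ref{lem:venn} applies with $c=2$.
\end{proof}

\begin{example}
Let $n=7$. Writing $\Rightarrow$ for a jump and $\to$ for a sweep of some $B_y(H_y)$, the construction is
\[
7654321\Rightarrow7463251\to7432651\Rightarrow7246531\to7265431\Rightarrow2176543 .
\]
The positions of its $(2^7-2)/7=18$ flips are
\[
3,2,4,5,\quad 3,4,\quad 3,2,4,5,\quad 3,4,\quad 6,5,4,3,1,2.
\]
\end{example}

The freedom in the construction yields doubly exponentially many diagrams.

\begin{corollary}\label{cor:count}
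For every prime $n\ge11$ there are at least $2^{3^{(n-11)/2}}/n!$ simple convex symmetric $n$-Venn diagrams, no two of which are related by a homeomorphism of the plane.
\end{corollary}

\begin{proof}
Any sweep of $H_2=Z[5,n-1]$ from $\om[5,n-1]$ may be used in the proof of Theorem~\ref{thm:main}. The family $Z[5,10]$ has two sweeps from $\om[5,10]$ to $(6,5,8,7,10,9)$: attach the pair $(6,5)$ last, or attach the pair $(10,9)$ last. The first exchanges $5$ and $7$ once, and the second does so three times.

Attach the remaining $(n-11)/2$ pairs on the left. The sweep of $Z[5,10]$ is then used $3^{(n-11)/2}$ times, once for each word in $Z[11,n-1]$, and Lemma~\ref{lem:prod} allows an independent choice each time. Different choices give different sets of crossings, where a crossing is recorded by its two curves and the curves that enclose it. Each homeomorphism class has at most $n!$ labelings.
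\end{proof}

\section{Polar symmetry}\label{sec:polar}

\subsection{Symmetric tilings}

A marked descent lies at the right end of its block, so the set $F$ is not compatible with reflections. We replace the descent by a feature in the middle of the block. Let
\[
P=\{00,01,11\},\qquad W=\{001,011\},
\]
and call these five words {\em tiles}. Both $P$ and $W$ are preserved by reversing and complementing a word.

A nonconstant cyclic word has exactly one tiling. Indeed, no tile contains a descent, so each block $0^i1^j$ is tiled separately. The tile containing both a $0$ and a $1$ is absent, or is $01$, $001$ or $011$, according as the parities of $(i,j)$ are (even, even), (odd, odd), (even, odd) or (odd, even). In particular, the $W$-tiles correspond to the marked descents.

For an interval $[a,b]$ of even length, let $X[a,b]$ be the family of words that have a tiling whose sequence of types $P,W$ is a palindrome. For length $0$ or $2$ this is $Z[a,b]$. For larger lengths,
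\begin{equation}\label{eq:X}
X[a,b]=\bigl(P\times X[a+2,b-2]\times P\bigr)\ \sqcup\ \bigl(W\times X[a+3,b-3]\times W\bigr),
\end{equation}
where the second part is absent for length $4$. The union is disjoint by uniqueness of tilings, applied after prefixing the word with $001$. Put
\[
\iota[a,b]:=(a+1,a,\ a+3,a+2,\ \dots,\ b,b-1).
\]

\begin{lemma}\label{lem:X}
The family $X[a,b]$ has a sweep from $\iota[a,b]$ to $\om[a,b]$.
\end{lemma}

\begin{proof}
We use induction on the length, the cases $0$ and $2$ being trivial. Write $X'$ and $\iota'$ for the family and the flag of $[a+2,b-2]$. Attaching $(b,b-1)$ on the right gives a sweep of $U=X'\times P$ from $\iota[a+2,b]$ to $\om[a+2,b]$. Between its last two stages, this sweep passes from $b\,\iota'\,(b-1)$ to $b\,(b-1)\,\iota'$ by moving $b-1$ across $\iota'$. For length $4$, attach $(a+1,a)$ on the left to finish.

Suppose that the length is at least $6$. Flipping $\iota'$ at all odd positions, and then at all even positions, is a jump to $(a+2)\,\iota[a+3,b-3]\,(b-2)$. By induction and Lemma~\ref{lem:glue}, the family
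\[
V=C(\iota')\cup\{S\cup\{a+2\}:S\in X[a+3,b-3]\}
\]
on $[a+2,b-2]$ is sweepable from $\iota'$. Its second part is disjoint from $X'$ by~\eqref{eq:X}. Thus $V\times2^{\{b-1\}}$ has a sweep from $\iota'\,(b-1)$ to $(b-1)\,\iota'$. Use this sweep, with $b$ in front, in place of the move of $b-1$ above. We obtain a sweep from $\iota[a+2,b]$ to $\om[a+2,b]$ of the larger family
\[
U^+=U\ \sqcup\ \bigl(1\times X[a+3,b-3]\times W\bigr),
\]
where $1$ denotes the letter at $a+2$.

By~\eqref{eq:X}, we have $X[a,b]=(00\times U^+)\sqcup(01\times U^+)\sqcup(11\times U)$. Lemma~\ref{lem:prod} with $\pi=(a+1,a)$ completes the proof.
\end{proof}

\subsection{Eleven and thirteen curves}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
For $n\le13$, a tiling has one or three $W$-tiles. If it has three, the numbers of $P$-tiles between them are $0,0,1$ for $n=11$, and $0,0,2$ or $0,1,1$ for $n=13$, in some order. In every case exactly one $W$-tile is the center of a palindrome of types going around the whole cycle. Hence $W\times X[4,n]$, with $W$ on the positions $1,2,3$, contains exactly one member of each necklace.

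Write $\iota$ and $\om$ for the flags of $[4,n]$, and let $\Sigma$ be the sweep of Lemma~\ref{lem:X}. Reverse every flag of $\Sigma$, and replace each entry $i$ by $n+4-i$. This fixes $\iota$ and $\om$, and reverses and complements the words. So it gives another sweep $\Sigma^*$ of $X[4,n]$ from $\iota$ to $\om$. Now perform the following steps.
\begin{enumerate}[(1)]
\item Use $\Sigma$ to go from $3\,\iota\,2\,1$ to $3\,\om\,2\,1$.
\item Flip at positions $n-2,n-3,\dots,2$, reaching $3\,2\,\om\,1$.
\item Use $\Sigma^*$ backwards, reaching $3\,2\,\iota\,1$.
\item Flip at positions $1,3,\dots,n-2$, reaching $(2,3,\dots,n,1)$.
\item Flip at positions $2,4,\dots,n-1$, reaching $-1+(3\,\iota\,2\,1)$.
\end{enumerate}
As in Lemma~\ref{lem:prod}, steps (1)--(3) create all of $W\times X[4,n]$ except for the inner sets of the first flag. Steps (4) and (5), which are the zigzag border used in~\cite{MR12}, form a jump and create rotations of these inner sets. So Lemma~\ref{lem:venn} applies with $c=-1$.

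Read the periodic sequence of positions in the order (5), (1), (2), (3), (4). Reversing it and replacing each position $k$ by $n-k$ exchanges (5) with (4) and (1) with (3), and preserves (2). Thus the family of graphs of the functions $h_i$ in Lemma~\ref{lem:venn} is invariant under $(\theta,h)\mapsto(\theta_0-\theta,\,n+1-h)$ for some $\theta_0$. Draw these graphs on the sphere, with longitude $\theta$ and latitude proportional to $h-(n+1)/2$. The symmetry becomes a half-turn that exchanges the poles.
\end{proof}

\begin{example}
By~\eqref{eq:X}, the family $X[a,b]$ has $1,3,9,31,93,315$ members for lengths $0,2,4,6,8,10$. The last two numbers are $(2^n-2)/(2n)$ for $n=11$ and $n=13$, as they should be.
\end{example}

\section{Final remarks and open problems}\label{sec:final}

Table~\ref{tab:summary} compares our results with the earlier ones known to us.

\begin{table}[htb]
\centering
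\begin{tabular}{l|c|c}
Symmetric diagrams that are & Earlier & In this paper\\ \hline\hline
simple & primes $n\le23$ \cite{MR14,Dzoba} & all primes (Theorem~\ref{thm:main})\\ \hline
simple and convex & primes $n\le13$ \cite{MR14} & all primes (Theorem~\ref{thm:main})\\ \hline
simple, convex and polar symmetric & primes $n\le7$ \cite{Edwards,RW} & $n=11,13$ (Theorem~\ref{thm:polar})
\end{tabular}
\caption{Existence of simple symmetric Venn diagrams.}
\label{tab:summary}
\end{table}

We have not been able to extend Theorem~\ref{thm:polar} to larger primes. Lemma~\ref{lem:X} holds for all lengths, but for $n\ge17$ there are tilings whose cyclic sequence of types has no reflection symmetry, and these are not reached.

\begin{problem}
Is there a simple, convex, polar symmetric $n$-Venn diagram for every prime $n$?
\end{problem}

The proof of Corollary~\ref{cor:count} varies only an exponentially small part of the diagram.

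\begin{problem}
Is the number of simple convex symmetric $n$-Venn diagrams at least $\exp(\varepsilon2^n/n)$, for some $\varepsilon>0$ and all large primes $n$?
\end{problem}

\end{document}
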